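\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Fbar}{\overline{\F}_p}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}

\title{Gonality of Shimura curves and of their reductions}
\author{Claude}
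\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a compact congruence Shimura curve of genus $g$, over any totally real field, has geometric gonality greater than $(g-1)/9$ modulo every good prime that is odd and unramified. For Shimura curves over $\Q$ we obtain the bound $(g-1)/8$ at all good primes.

By varying the prime, we also prove over $\C$ the lower bounds for the gonality, and for the degrees of linear series of every dimension, that were previously known only under Selberg's eigenvalue conjecture.
\end{abstract}

\maketitle

\section{Introduction}

For a curve $C$ over an algebraically closed field, the \textit{gonality} $\gon C$ is the smallest degree of a finite morphism from $C$ to $\PP^1$. If $C$ has genus $g$, then $\gon C\leq (g+3)/2$. We are concerned with lower bounds of the same order for the Shimura curves attached to quaternion division algebras over totally real fields.

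In characteristic zero such bounds come from analysis. Abramovich \cite{abramovich} deduced from the inequality of Li and Yau \cite{LiYau} that a Shimura curve $X$ satisfies $\gon X\geq \lambda_1(g-1)/2$, where $\lambda_1$ is the first positive eigenvalue of the hyperbolic Laplacian; see also Zograf \cite{Zograf}. The estimates of Kim and Sarnak \cite{KimSarnak} and of Blomer and Brumley \cite{BlomerBrumley} turn this into $\gon X\geq \frac{975}{8192}(g-1)$. Selberg's conjecture $\lambda_1\geq 1/4$ would give $(g-1)/8$. Inequalities of this kind are the starting point for the classification of Shimura curves of small genus or gonality \cite{LMR,Voight,MPSS}.

In characteristic $p$ the usual substitute is Ogg's count of supersingular points \cite{Ogg74}. Modulo a good prime of norm $q$, a suitable model of $X$ has at least $(q-1)(g-1)$ points over $\F_{q^2}$ \cite{Ihara81}. Hence every function defined over that field has degree at least $\frac{q-1}{q^2+1}(g-1)$. Nguyen and Saito \cite{NguyenSaito} and Poonen \cite{Poonen} pass to the algebraic closure by the Castelnuovo--Severi inequality, at the cost of a square root. The resulting bound has order $\sqrt{g/q}$, so it says nothing about a given curve once $q$ is large. For modular curves, Poonen \cite[Section 1]{Poonen} suggested that the geometric gonality should satisfy a linear bound with a constant independent of $p$.

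We prove such a bound for compact Shimura curves. Write $\kappa(X)$ for the hyperbolic area of $X$ divided by $4\pi$, so that $\kappa(X)\geq g(X)-1$. A prime $\fp$ is \textit{good} if it divides neither the discriminant of the quaternion algebra nor the level, and $X_\fp$ is then the reduction of $X$ over $\Fbar$. Precise definitions are in Section \ref{sec:notation}.

\begin{thm}\label{thm:main}
Let $X$ be a Shimura curve over a totally real field $F$, and let $\fp\mid p$ be a good prime.
\begin{itemize}
\item[(a)] If $F_\fp=\Q_p$, then $\gon X_\fp>\kappa(X)/8$.
\item[(b)] If $p$ is odd and $F_\fp/\Q_p$ is unramified, then
$$\gon X_\fp>\frac18\left(1-\frac1{p^2}\right)\kappa(X)\geq\frac{g(X)-1}{9}.$$
\item[(c)] There is a constant $c_F>0$, depending only on $F$, such that $\gon X_\fp\geq c_F\,\kappa(X)$ for all $X$ and all good $\fp$.
\end{itemize}
\end{thm}

For $F=\Q$, part (a) covers every good prime. Its constant is the one predicted over $\C$ by Selberg's conjecture. The same agreement holds for linear series of higher dimension, where the spectral bound is the inequality $d\geq \frac{r}{r+1}\lambda_1\kappa(X)$ of Bourguignon, Li and Yau \cite{BLY}.

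\begin{thm}\label{thm:complex}
Let $X$ be a Shimura curve, viewed over $\C$. If $X$ has a $g^r_d$ with $r\geq1$, then
$$d>\frac{r}{4(r+1)}\,\kappa(X).$$
In particular, $\gon X>(g(X)-1)/8$.
\end{thm}

We record two consequences. In the first one the field, the algebra, the level and the prime all vary.

\begin{cor}\label{cor:finite}
For each $d$, only finitely many Shimura curves, up to isomorphism over $\C$, have gonality at most $d$ modulo some good prime that is odd and unramified.
\end{cor}

\begin{cor}\label{cor:area}
A cocompact congruence arithmetic Fuchsian group of genus $g$ has coarea less than $32\pi\lfloor (g+3)/2\rfloor$. In particular, in genus $0$ the coarea is less than $32\pi$.
\end{cor}

Our method is closest to that of St\"ohr and Voloch \cite{SV}, which goes back to Stepanov (see \cite{Bombieri}). Ogg's count can be phrased as follows. A function $f$ agrees with its Frobenius pullback $\Phi^*f$ at the supersingular points, so $f-\Phi^*f$ has many zeros. These zeros are in general simple, and this is why a factor of $q$ is lost. We replace $f$ by a function that agrees with $\Phi^*f$ at the supersingular points to order about $q/2$. It is obtained from a Pad\'e approximant to $f$ in the coordinate given by the Gauss--Manin connection.

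The main issue is to show that the new function differs from $\Phi^*f$. For this we use a differentiation argument in the style of Shidlovskii's lemma \cite{Shidlovskii}, together with the non-vanishing of the $p$-curvature. Its relation to the Kodaira--Spencer map is due to Katz \cite{Katz72}. The underlying projective structure on $X_\fp$ is classical. It appears in Ihara's Schwarzian equations \cite{Ihara74} and in Mochizuki's indigenous bundles \cite{Mochizuki}, and structures of higher level were studied by Hoshi \cite{Hoshi}. No estimates for automorphic forms are used.

We do not obtain a constant independent of $F$ at ramified primes or at all primes above $2$. The reasons are explained in Section \ref{sec:limits}.

\section{Notation}\label{sec:notation}

Let $F$ be a totally real number field and $B$ a quaternion division algebra over $F$ that is split at exactly one real place. A compact open subgroup $U$ of $(B\otimes_\Q\mathbb{A}_f)^\times$ defines a smooth projective curve $M_U$ over $F$. By a \textit{Shimura curve over $F$} we mean a geometrically connected component $X$ of some $M_U$. Thus $X(\C)=\Gamma\backslash\HH$ for a cocompact congruence group $\Gamma\subset\PSL_2(\R)$. We put
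$$\kappa(X):=\frac{\area(\Gamma\backslash\HH)}{4\pi}.$$
By Gauss--Bonnet, $\kappa(X)\geq g(X)-1$, with equality if $\Gamma$ is torsion-free. A \textit{cocompact congruence arithmetic Fuchsian group} is a subgroup of $\PSL_2(\R)$ that contains such a $\Gamma$ with finite index.

A prime $\fp$ of $F$ is \textit{good} if $B$ is split at $\fp$ and $U=\GL_2(\OO_\fp)\times U^\fp$. In this case $X$ has good reduction at every place above $\fp$. We fix any such place and denote the reduction by $X_\fp$. It is a smooth projective connected curve over $k:=\Fbar$. The norm of $\fp$ is written $q=p^m$, and we put $Q:=q/p$. The absolute Frobenius of a scheme of characteristic $p$ is denoted by $\sigma$.

A $g^r_d$ on a curve $C$ is an $(r+1)$-dimensional subspace $V\subseteq H^0(C,L)$, where $\deg L=d$. For $C$ over $k$ we write $K=k(C)$. Given a separating element $t\in K$, we put $\partial=d/dt$. We denote by
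$$\tau_T:K\to K[[T]],\qquad \tau_T(h)=\sum_{j\geq0}D^{(j)}(h)\,T^j,$$
the Taylor homomorphism, determined by $\tau_T(t)=t+T$. Applying $\tau_Y$ to the coefficients of $\tau_T(h)$ gives $\tau_{T+Y}(h)$. The Hasse derivatives $D^{(j)}$ with $0<j<Q$ are $K^Q$-linear, and their common kernel is $K^Q$.

\section{Shimura curves modulo \texorpdfstring{$\fp$}{p}}\label{sec:models}

In this section we collect the properties of $X_\fp$ that we need.

\begin{thm}[Morita, Ihara, Carayol]\label{thm:carayol}
Let $\fp$ be good and let $U^\fp$ be sufficiently small. Then the groups $\Gamma$ are torsion-free, and $M_U$ has a smooth projective model $\mathbf M$ over $\OO_\fp$ with the following properties.
\begin{itemize}
\item[(a)] The pro-\'etale cover of $\mathbf M$ obtained by shrinking $U^\fp$ carries a $p$-divisible $\OO_\fp$-module $\GG$ of dimension $1$ and $\OO_\fp$-height $2$. The ring $\OO_\fp$ acts on its Lie algebra through the structure map, and $\GG[\fp]$ descends to $\mathbf M$.
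\item[(b)] At every $k$-point, $\GG$ is the universal deformation of its fibre.
\item[(c)] Call a $k$-point supersingular if the fibre of $\GG$ is connected. The $q^2$-power Frobenius acts on the supersingular points in the same way as an automorphism of $\mathbf M$, given by an element of the centre of $\GL_2(F_\fp)$.
\item[(d)] A component of $\mathbf M\otimes k$ of genus $g$ has $(q-1)(g-1)$ supersingular points.
\end{itemize}
\end{thm}
\begin{proof}
Good reduction is due to Morita \cite{Morita}. For $F\neq\Q$, see \cite[\S1.4 and \S6]{Carayol} for (a) and (b), and \cite[\S11]{Carayol} for (c).

For $F=\Q$, the model parametrizes abelian surfaces $A$ with quaternionic multiplication \cite{Buzzard}, and $A[p^\infty]\simeq\GG^2$. Then (b) is the Serre--Tate theorem. Part (c) holds because $A[p]$ is the kernel of the $p^2$-power Frobenius when $A$ is supersingular.

For (d) see \cite{Ihara81}. When $\fp$ is unramified, it is also reproved in Proposition \ref{prop:structure}.
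\end{proof}

We say that $X$ is \textit{fine at $\fp$} if $U^\fp$ is small enough for this theorem to apply. Then $\kappa(X)=g(X)-1\geq1$.

\begin{lem}\label{lem:fine}
Let $\fp$ be good for $X$. There is a Shimura curve $X'$, fine at $\fp$, with a separable morphism $X'_\fp\to X_\fp$ of degree $\kappa(X')/\kappa(X)$. In particular,
$$\frac{\gon X_\fp}{\kappa(X)}\geq\frac{\gon X'_\fp}{\kappa(X')}.$$
\end{lem}
\begin{proof}
Replace $U^\fp$ by a small open normal subgroup, and let $X'$ be a component above $X$. Then $X=X'/G$ for a group $G$ of automorphisms of order $\kappa(X')/\kappa(X)$. The smooth model of $X$ is the quotient by $G$ of the smooth model of $X'$. So $X'_\fp\to X_\fp$ is $G$-invariant and has degree $\#G$. As $g(X')\geq2$, the group $G$ acts faithfully on $X'_\fp$ \cite[Theorem 1.11]{DM}. Hence this morphism is Galois.
\end{proof}

From now until the end of Section \ref{sec:results}, the curve $X$ is fine at $\fp$. We put $C=X_\fp$ and $\kappa=g(C)-1$, and we let $S\subset C(k)$ be the set of supersingular points.

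\begin{lem}\label{lem:Phi}
There is a purely inseparable $k$-morphism $\Phi:C\to C$ of degree $q^2$ that fixes every point of $S$. In particular, $\Phi^*K=K^{q^2}$.
\end{lem}
\begin{proof}
Compose the $q^2$-power Frobenius endomorphism of $\mathbf M\otimes k$ with the inverse of the automorphism in Theorem \ref{thm:carayol}(c). The result fixes all supersingular points. Since $S\neq\emptyset$, it preserves $C$.
\end{proof}

\begin{prop}\label{prop:structure}
Suppose that $F_\fp/\Q_p$ is unramified. There exist a vector bundle $E$ of rank $2$ on $C$ with a connection $\nabla$, a horizontal line subbundle $N\subset E$, and a line subbundle $\omega$ of $H:=(\sigma^{m-1})^*E$ with the following properties. Here $H$ has the pullback connection and $\Sigma:=(\sigma^{m-1})^*N\subset H$.
\begin{itemize}
\item[(i)] The Kodaira--Spencer map $\omega\to (H/\omega)\otimes\Omega^1_C$ is an isomorphism.
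\item[(ii)] We have $\deg H=0$, $\deg\omega=\kappa$ and $\deg\Sigma=-q\kappa$.
\item[(iii)] The fibres $\Sigma_x$ and $\omega_x$ coincide exactly when $x\in S$, and $\#S=(q-1)\kappa$.
\item[(iv)] For every separating $t\in K$, the generic fibre of $E$ has a basis $u,v$ such that $v$ spans $N$ and
$$\nabla_\partial v=0,\qquad\nabla_\partial u=t^{p-1}v.$$
\end{itemize}
\end{prop}
\begin{proof}
Let $\mathbb D$ be the value on $C$ of the contravariant Dieudonn\'e crystal of $\GG[p]$ \cite{BBM}. It is a vector bundle of rank $2m$ with a connection, a Hodge line subbundle $\omega$, and horizontal maps $\mathsf F:\sigma^*\mathbb D\to\mathbb D$ and $\mathsf V:\mathbb D\to\sigma^*\mathbb D$. These satisfy
$$\ker\mathsf F=\im\mathsf V=\sigma^*\omega,\qquad \ker\mathsf V=\im\mathsf F,$$
also on every fibre. Write $\mathbb D=\bigoplus_{i\in\Z/m\Z}H_i$, where $a\in\OO_\fp/p=\F_q$ acts on $H_i$ as $a^{p^i}$. Each $H_i$ has rank $2$, and $\omega\subset H_0$.

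It follows that $\mathsf F:\sigma^*H_i\to H_{i+1}$ is an isomorphism for $i\neq0$. Put $E=H_1$ and $N=\mathsf F(\sigma^*H_0)$. Then $\mathsf F^{m-1}$ identifies $H$ with $H_0$, compatibly with the connections, and
\begin{equation}\label{eq:conj}
N\simeq\sigma^*(H/\omega),\qquad E/N\simeq\sigma^*\omega.
\end{equation}

(i) Suppose the map vanishes at $x$. Then the Hodge filtration is constant to first order at $x$. By Grothendieck--Messing theory \cite{Messing}, the deformation of the $\OO_\fp$-module $\GG_x$ to $\OO_{C,x}/\fm_x^2$ is trivial. This contradicts Theorem \ref{thm:carayol}(b).

(ii) By \eqref{eq:conj} we have $\deg E=p\deg H$, while $\deg H=Q\deg E$. So both degrees vanish. Now (i) gives $\deg\omega=\kappa$, and \eqref{eq:conj} gives $\deg\Sigma=-q\kappa$.

(iii) On the fibre $H_x$, the semilinear map $\mathsf F^m$ has kernel $\omega_x$ and image $\Sigma_x$. These coincide if and only if $\mathsf F$ is nilpotent at $x$, that is, if and only if $\GG_x$ is connected. Thus $S$ is the zero set of $\Sigma\to H/\omega$. This is a section of a line bundle of degree $(q-1)\kappa$. Its zeros are simple: at a multiple zero, $\omega$ would agree to first order with the horizontal subbundle $\Sigma$, contrary to (i).

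(iv) We first compute the $p$-curvature $\psi$ of $E$ at a closed point with local parameter $t_0$, and write $\partial_0=d/dt_0$. Evaluate the crystal of $\GG$ on $W(k)[[t_0]]$, with the Frobenius lift $t_0\mapsto t_0^p$. Let $e$ be an element of the component of index $0$ that lifts a generator of $\omega$. Then $\mathsf F(1\otimes e)=pu_0$ for some $u_0$. By (i), the element $v_0=\mathsf F(1\otimes\nabla_{\partial_0}e)$ lifts a generator of $N$. The horizontality of $\mathsf F$ says that
$$\nabla_{\partial_0}\mathsf F(1\otimes h)=p\,t_0^{p-1}\,\mathsf F(1\otimes\nabla_{\partial_0}h)$$
for all $h$. Hence $\nabla_{\partial_0}u_0=t_0^{p-1}v_0$ and $\nabla_{\partial_0}v_0\equiv0\pmod p$. Therefore $\nabla_{\partial_0}^pu_0\equiv-v_0$ and $\nabla_{\partial_0}^pv_0\equiv0$ modulo $p$. As $\psi$ is linear, $u_0$ and $v_0$ are independent modulo $p$. So $\psi$ is non-zero, kills $N$, and has image in $N$.

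Thus $N$ and $E/N$ have zero $p$-curvature. By Cartier's theorem \cite[Theorem 5.1]{Katz70} they have horizontal bases over $K$. This gives a basis $u,v$ of $E$ over $K$ with $\nabla_\partial v=0$ and $\nabla_\partial u=hv$ for some $h\in K$. Since $1,t,\dots,t^{p-1}$ is a basis of $K$ over $K^p$, we can write $h=\partial h_1+h_2^p\,t^{p-1}$. Replace $u$ by $u-h_1v$. We have $h_2\neq0$ because $\psi\neq0$, and it remains to replace $v$ by $h_2^pv$.
\end{proof}

\section{Lower bounds}\label{sec:lb}

In this section $F_\fp/\Q_p$ is unramified. We prove the inequality from which our main bounds will follow.

\subsection{Parallel transport}

Let $\mathcal I$ be the ideal of the diagonal in $C\times C$. Let $\Delta_M$ be the subscheme defined by $\mathcal I^M$, and let $\pi_1,\pi_2$ be the projections. For a local coordinate $t$ put $T=\pi_2^*t-\pi_1^*t$. On $\Delta_p$, the connection defines the Taylor isomorphism
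\begin{equation}\label{eq:taylor}
\pi_2^*E\to\pi_1^*E,\qquad \pi_2^*e\mapsto\sum_{j=0}^{p-1}\pi_1^*(\nabla_\partial^je)\frac{T^j}{j!}.
\end{equation}
It is independent of $t$ and compatible with tensor operations, and its inverse is obtained by exchanging the two factors \cite[\S4]{BO}. It preserves $N$.

The endomorphism $\sigma^{m-1}$ of $C\times C$ maps $\Delta_q$ into $\Delta_p$. Pulling back \eqref{eq:taylor} along it, we obtain an isomorphism
$$\epsilon:\pi_2^*H\to\pi_1^*H\quad\text{on }\Delta_q,\qquad\text{with}\quad\epsilon(\pi_2^*\Sigma)=\pi_1^*\Sigma.$$

\subsection{The basic inequality}

Let $V\subseteq H^0(C,L)$ be a $g^r_d$ with $r\geq1$, and let $n\geq0$. Put
$$W_n:=V\otimes_k\Sym^n(H^\vee).$$
This bundle has rank $(r+1)(n+1)$ and degree $0$. Its sections are $V$-valued homogeneous polynomials of degree $n$ on $H$. We evaluate them in two ways.

For $1\leq M\leq q$, restrict a polynomial to the line $\epsilon(\pi_2^*\omega)\subset\pi_1^*H$, and map $V$ to $\pi_2^*L$. This defines an $\OO_C$-linear map
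$$j_M:W_n\to J_M:=\pi_{1*}\bigl(\pi_2^*(L\otimes\omega^{-n})|_{\Delta_M}\bigr).$$
The bundle $J_M$ has a filtration with quotients $L\otimes\omega^{-n}\otimes(\Omega_C^1)^{\otimes i}$ for $0\leq i<M$. So it has rank $M$, and
\begin{equation}\label{eq:degJ}
\deg J_M=M(d-n\kappa)+M(M-1)\kappa.
\end{equation}

Alternatively, restrict a polynomial to $\Sigma$, and map $V$ to $\Phi^*L$. This defines
$$\rho:W_n\to\Phi^*L\otimes\Sigma^{-n}.$$
The target is a line bundle of degree $q^2d+nq\kappa$.

\begin{prop}\label{prop:basic}
Put $c=(r+1)(n+1)-1$, and let $c\leq M\leq q$. Suppose that $\ker j_c$ has rank one, that $j_M$ vanishes on it, and that $\rho$ does not. Then
$$(q^2+c)\,d\geq\bigl((c-n)(q-c)+(M-c)(q-1)\bigr)\kappa.$$
\end{prop}
\begin{proof}
Let $\mathcal K=\ker j_c$. The image of $j_c$ has rank $c$, which is the rank of $J_c$. Since $\deg W_n=0$, it follows that $\deg\mathcal K\geq-\deg J_c$.

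Let $x\in S$, and consider the closed subscheme $\operatorname{Spec}(\OO_{C,x}/\fm_x^M)\times\{x\}$ of $\Delta_M$. On it $\pi_2$ is constant with value $x$. So is $\Phi\circ\pi_1$, because $\Phi(x)=x$ and $\Phi$ has ramification index $q^2\geq M$. As $\omega_x=\Sigma_x$, on this subscheme we also have
$$\epsilon(\pi_2^*\omega)=\epsilon(\pi_2^*\Sigma)=\pi_1^*\Sigma.$$
Hence the restriction of $j_M$ to this subscheme is the reduction of $\rho$ modulo $\fm_x^M$. Therefore the non-zero map of line bundles $\rho|_{\mathcal K}$ vanishes to order at least $M$ at each point of $S$. Comparing degrees and using \eqref{eq:degJ}, we get
$$M(q-1)\kappa\leq q^2d+nq\kappa+c(d-n\kappa)+c(c-1)\kappa.$$
This rearranges to the stated inequality.
\end{proof}

\subsection{Coordinates}

The hypotheses of Proposition \ref{prop:basic} can be checked at the generic point, where everything is explicit. Fix $t,u,v$ as in Proposition \ref{prop:structure}(iv), and use the same letters for the pullbacks of $u$ and $v$ to $H$. The local ring of $\Delta_q$ at its generic point is $K[T]/(T^q)$, with $\pi_1^*h=h$ and $\pi_2^*h=\tau_T(h)$. Let $\Lambda(T)$ be the reduction modulo $p$ of
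$$\frac{(t+T)^p-t^p-T^p}{p}\in\Z[t,T].$$
By \eqref{eq:taylor}, we have $\epsilon(\pi_2^*v)=v$ and $\epsilon(\pi_2^*u)=u+\Lambda(T)^Qv$.

The line $\omega$ differs from $\Sigma=Kv$, so it is spanned by $u+\zeta v$ for some $\zeta\in K$. Hence $\epsilon(\pi_2^*\omega)$ is spanned by $u+Z(T)v$, where
$$Z(T):=\tau_T(\zeta)+\Lambda(T)^Q\in K[[T]].$$
We have $Z(0)=\zeta$, and $Z'(0)\neq0$ by Proposition \ref{prop:structure}(i).

We identify a homogeneous polynomial of degree $n$ on $H$ with its value at $u+wv$. This is a polynomial in $K[w]$ of degree at most $n$. We also trivialize $L$ at the generic point, so that $V\subset K$, and we choose a basis $f_0,\dots,f_r$ of $V$. For $s=\sum_if_i\otimes a_i(w)$ we then have
\begin{equation}\label{eq:coords}
j_M(s)=\sum_i\tau_T(f_i)\,a_i(Z(T))\bmod T^M,\qquad\rho(s)=\sum_i\Phi^*(f_i)\,a_{i,n},
\end{equation}
where $a_{i,n}$ is the coefficient of $w^n$ in $a_i$.

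Finally, let $\delta$ be the derivation of $K^Q(w)$ given by
$$\delta(h^Q)=(\partial h)^Q\quad(h\in K),\qquad\delta(w)=-t^{(p-1)Q}.$$
The derivation $\delta^p$ kills $K^Q$ and sends $w$ to $-(p-1)!=1$. Thus
\begin{equation}\label{eq:pcurv}
\delta^p=\partial/\partial w.
\end{equation}

\section{Results}\label{sec:results}

\subsection{Lower bounds obtained by counting supersingular points}

We begin with Ogg's count, in a form that does not require the map to be defined over $\F_{q^2}$. Here $\fp$ may be ramified.

\begin{prop}\label{prop:count}
We have $\gon C\geq\frac{q-1}{q^2+1}\kappa$.
\end{prop}
\begin{proof}
Let $f:C\to\PP^1$ have degree $d\geq1$. The morphisms $f$ and $f\circ\Phi$ have degrees $d$ and $q^2d$. So they are distinct and agree in at most $(q^2+1)d$ points. They agree on $S$, which has $(q-1)\kappa$ elements.
\end{proof}

\subsection{Lower bounds obtained from Wronskians}

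\begin{prop}\label{prop:wronskian}
Suppose that $F_\fp=\Q_p$. Let $V$ be a $g^r_d$ on $C$ whose basis $f_0,\dots,f_r$ is linearly independent over $K^p$. Then for every integer $c\equiv-1\pmod{r+1}$ with $1\leq c\leq p$,
$$d\geq\frac r{r+1}\cdot\frac{(c+1)(p-c)}{p^2+c}\,\kappa.$$
In particular, $d>\frac{r}{4(r+1)}\kappa$ if $r=1$ or $p>4r^2$.
\end{prop}
\begin{proof}
Write $c=(r+1)(n+1)-1$, so that $0\leq n<p$. Let $W$ be the generic fibre of $W_n$. Since $Q=1$, the connection on $W$ is $1\otimes\delta$, which we denote by $\delta$. Applying the inverse of \eqref{eq:taylor} to $W_n$, we find
$$j_M(s)=\sum_{l<M}\tau_T\bigl(j_1(\delta^ls)\bigr)\frac{(-T)^l}{l!}\bmod T^M.$$
So $j_M(s)=0$ if and only if $j_1(\delta^ls)=0$ for all $l<M$.

Let $A_0\subset W$ be the kernel of $\rho$. It has dimension $c$. As $\Phi^*f_i\in K^p$, formula \eqref{eq:coords} gives $\rho(\delta s)=\partial\rho(s)$. Hence $A_0$ is stable under $\delta$. Put $A_i=A_0\cap\ker j_i$ for $1\leq i\leq c$. Then $A_{i+1}\subseteq A_i$ and $\delta A_{i+1}\subseteq A_i$.

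We claim that $A_c=0$. Otherwise $A_i=A_{i+1}\neq0$ for some $i<c$. This space is stable under $\delta$ and is killed by $j_1$. By \eqref{eq:pcurv} it is stable under $\partial/\partial w$. Since $n<p$, its intersection with $V\otimes K$ is non-zero. That intersection is stable under $1\otimes\partial$, so its basis in reduced echelon form has entries in $\ker\partial=K^p$. Applying $j_1$ to a vector of this basis gives a non-trivial relation between $f_0,\dots,f_r$ over $K^p$. This contradiction proves the claim.

As $\dim W=c+1$, the kernel of $j_c$ is non-zero. By the claim it has dimension one and is not killed by $\rho$. The first assertion now follows from Proposition \ref{prop:basic} with $M=c$, because $c-n=\frac r{r+1}(c+1)$.

If $p>4r^2$, choose $c\equiv-1\pmod{r+1}$ with $|c-\frac{p-1}2|\leq r$. Then $1\leq c\leq p$, and
$$4(c+1)(p-c)\geq(p+1)^2-4r^2>p^2+p\geq p^2+c.$$
If $r=1$ and $p\in\{2,3\}$, the choice $c=1$ gives $d\geq\kappa/5$.
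\end{proof}

\subsection{Lower bounds obtained from continued fractions}

In this subsection $p$ is odd, $F_\fp/\Q_p$ is unramified and $m\geq2$. The previous argument does not apply, since $H$ now has zero $p$-curvature and we need derivatives of order greater than $p$. Some values of $n$ may be unusable. We show that a usable one always lies close to $q/4$.

Let $f\in K$ have degree $d=\gon C$. By minimality $f\notin K^p$, so $\partial f\neq0$. Let $V$ be the $g^1_d$ spanned by $1$ and $f$. For $R\in K(w)$ regular at $w=\zeta$, put
$$\mu(R):=\ord_T\bigl(R(Z(T))-\tau_T(f)\bigr)\in\Z_{\geq0}\cup\{\infty\}.$$
By the degree of $R$ we mean its degree as a map $\PP^1_K\to\PP^1_K$.

Since $Z'(0)\neq0$, the substitution $w=Z(T)$ turns $\tau_T(f)$ into a power series in $\xi^{-1}$, where $\xi=1/(w-\zeta)$. Expand it as a continued fraction over $K[\xi]$. The standard properties of the convergents $R_i=\alpha_i/\beta_i$, with $\alpha_i,\beta_i\in K[\xi]$, are as follows (see \cite{Schmidt}).
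\begin{itemize}
\item We have $R_0=f$, and the degrees $n_i$ of the $R_i$ satisfy $0=n_0<n_1<\cdots$.
\item We have $\mu(R_i)=n_i+n_{i+1}$. Here $n_{i+1}=\infty$ if the expansion stops at $R_i$.
\item We have $\alpha_{i+1}\beta_i-\alpha_i\beta_{i+1}=\pm1$. Hence $R_i$ and $R_{i+1}$ take different values in $\PP^1(K)$ at $\xi=0$, that is, at $w=\infty$.
\end{itemize}

Every odd integer $c\geq1$ satisfies $2n_i<c<2n_{i+1}$ for a unique $i$. We call $c$ \textit{admissible} if $R_i(\infty)\neq\Phi^*f$ for this $i$.

\begin{lem}\label{lem:admissible}
If $c\leq q$ is admissible, then
$$d\geq\frac{(c+1)(q-c)}{2(q^2+c)}\,\kappa.$$
\end{lem}
\begin{proof}
Put $n=n_i$ and $l=(c+1)/2$, so that $n<l\leq n_{i+1}$. Write $R_i=a/b$ with coprime $a,b\in K[w]$, and let $s=1\otimes a-f\otimes b$. This is a rational section of $W_n$.

By \eqref{eq:coords}, we have $j_M(s)=0$ for $M=n+l$, and $2n+1\leq M\leq c\leq q$. At least one of $a,b$ has degree $n$, so admissibility gives $\rho(s)\neq0$.

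Suppose that $1\otimes a'-f\otimes b'$ also lies in $\ker j_{2n+1}$. Then $ab'-a'b$ has degree at most $2n$ and vanishes to order at least $2n+1$ at $\zeta$. So it is zero, and $(a',b')$ is a $K$-multiple of $(a,b)$. Thus $\ker j_{2n+1}$ has rank one. Proposition \ref{prop:basic} now gives
$$(q^2+c)\,d\geq(q^2+2n+1)\,d\geq\bigl(l(q-1)-2n(n+1)\bigr)\kappa\geq l(q-c)\kappa,$$
where the last step uses $n\leq l-1$.
\end{proof}

The next lemma restricts the convergents that give inadmissible values. Its last step is the usual $p$-adic criterion for order sequences, as in \cite[\S1]{SV}.

\begin{lem}\label{lem:gap}
Let $R\in K(w)$ be regular at $\zeta$ and have degree $n\geq1$, and put $\mu=\mu(R)$. Suppose that
$$\mu\geq2n+1,\qquad 2n\leq q-Q,\qquad R(\infty)=\Phi^*f.$$
Then $\mu<q$, and there is a power $P$ of $p$ such that $P\mid Q$, $P\mid\mu$ and $\mu-2n<P$.
\end{lem}
\begin{proof}
Extend $\tau_Y$ to a homomorphism $\Theta:K(w)\to K(w)[[Y]]$ by setting $\Theta(w)=w-\Lambda(Y)^Q$. Write $\Theta(R)=\sum_{i\geq0}R^{[i]}Y^i$.

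\smallskip
\textit{Step 1: $R^{[j]}\neq0$ for some $j$ with $1\leq j\leq Q$.} Suppose not. Modulo $Y^Q$ the map $\Theta$ fixes $w$. Since $K(w)=K\otimes_{K^Q}K^Q(w)$, the vanishing of $R^{[1]},\dots,R^{[Q-1]}$ implies that $R\in K^Q(w)$. On this field we have $\Theta\equiv\mathrm{id}+Y^Q\delta\pmod{Y^{Q+1}}$, as one checks on $K^Q$ and on $w$. Hence $\delta R=R^{[Q]}=0$, and $\partial R/\partial w=0$ by \eqref{eq:pcurv}. On the other hand, $\mu\geq2$ gives
$$\frac{\partial R}{\partial w}(\zeta)\,Z'(0)=\partial f\neq0.$$
This is a contradiction. From now on, $j$ is the least positive integer with $R^{[j]}\neq0$.

\smallskip
\textit{Step 2: $R^{[j]}$ vanishes to order at most $2n-1$ at $\zeta$.} Write $R=a/b$ with coprime $a,b\in K[w]$, so that $b(\zeta)\neq0$. Then
$$\Theta(a)\,b-a\,\Theta(b)\equiv b^2R^{[j]}\,Y^j\pmod{Y^{j+1}}.$$
The left side is a polynomial in $w$ of degree at most $2n$. Its coefficient of $w^{2n}$ is $\tau_Y(a_n)b_n-a_n\tau_Y(b_n)$, where $a_n$ and $b_n$ are the coefficients of $w^n$ in $a$ and $b$. This is divisible by $Y^{q^2}$, because $a_n/b_n=\Phi^*f\in K^{q^2}$. So $b^2R^{[j]}$ is a non-zero polynomial of degree at most $2n-1$.

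\smallskip
\textit{Step 3: comparison with $\mu$.} Write
$$R(Z(T))-\tau_T(f)=\sum_{l\geq\mu}e_lT^l.$$
Apply to this identity the homomorphism $K[[T]]\to K[[T,Y]]$ that acts on $K$ by $\tau_Y$ and sends $T$ to $T-Y$. It sends $\tau_T(h)$ to $\tau_T(h)$ for every $h\in K$. It sends $\Lambda(T)$ to
$$\Lambda(T)-\Lambda(Y)+\frac{T^p-Y^p-(T-Y)^p}{p},$$
and the last term is homogeneous of degree $p$. Hence it sends $Z(T)$ to $Z(T)-\Lambda(Y)^Q$ modulo $(T,Y)^q$. We obtain
\begin{equation}\label{eq:shift}
\sum_{i\geq0}R^{[i]}(Z(T))\,Y^i-\tau_T(f)\equiv\sum_{l\geq\mu}\tau_Y(e_l)\,(T-Y)^l\pmod{(T,Y)^q}.
\end{equation}

The coefficient of $Y^j$ in \eqref{eq:shift} shows that $R^{[j]}$ vanishes at $\zeta$ to order at least $\min(\mu,q)-j$. By Steps 1 and 2,
$$\min(\mu,q)\leq2n-1+j\leq2n-1+Q<q.$$
Hence $\mu<q$ and $\mu-2n<j$.

Let $P_0$ be the largest power of $p$ dividing $\mu$. The coefficient of $Y^{P_0}T^{\mu-P_0}$ on the right side of \eqref{eq:shift} is $\pm\binom{\mu}{P_0}e_\mu$, which is non-zero by Lucas' theorem. So $R^{[P_0]}\neq0$, and therefore $j\leq P_0$. The number $P=\min(P_0,Q)$ is at least $j$, so it has the required properties.
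\end{proof}

\begin{prop}\label{prop:pade}
We have $\gon C>\frac18(1-p^{-2})\kappa$.
\end{prop}
\begin{proof}
Consider the interval
$$I=\left[\frac{q-Q}2,\ \frac{q+Q}2\right].$$
Since $p$ is odd, its endpoints are consecutive multiples of $Q$. We claim that $I$ contains an admissible integer.

Choose an odd $c_0\in I$, and let $i$ be such that $2n_i<c_0<2n_{i+1}$. We may assume that $c_0$ is not admissible, so that $R_i(\infty)=\Phi^*f$. Then $i\geq1$, because $R_0=f\neq\Phi^*f$. As $q\geq3Q$, we have $2n_i<(q+Q)/2\leq q-Q$. So Lemma \ref{lem:gap} applies to $R_i$. It shows that $\mu=n_i+n_{i+1}$ is finite, and that $h:=n_{i+1}-n_i$ is smaller than a common divisor $P$ of $\mu$ and $Q$.

The number $\mu$ and the endpoints of $I$ are multiples of $P$, and $|c_0-\mu|<h<P$. It follows that $\mu\in I$, and that at least one of $\mu-P$ and $\mu+P$ lies in $I$. Since $h+1\leq P$, at least one of the odd integers
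$$\mu-(h+1)=2n_i-1,\qquad\mu+(h+1)=2n_{i+1}+1$$
lies in $I$. They correspond to the convergents $R_{i-1}$ and $R_{i+1}$, whose values at $\infty$ differ from $R_i(\infty)=\Phi^*f$. So both are admissible, and the claim is proved.

For an admissible $c\in I$ we have $c<q$, and Lemma \ref{lem:admissible} gives
$$\frac d\kappa\geq\frac{(c+1)(q-c)}{2(q^2+c)}>\frac{c(q-c)}{2q^2}\geq\frac{q^2-Q^2}{8q^2}=\frac18\left(1-\frac1{p^2}\right).$$
This is the stated bound.
\end{proof}

\section{Proofs of the main results}

\subsection{Positive characteristic}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:fine} we may assume that $X$ is fine at $\fp$.

A function $f$ of least degree on $X_\fp$ is not a $p$-th power, so $1$ and $f$ are linearly independent over $K^p$. Hence (a) is the case $r=1$ of Proposition \ref{prop:wronskian}. Part (b) follows from (a) if $m=1$, and from Proposition \ref{prop:pade} if $m\geq2$.

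Only finitely many primes of $F$ are ramified or lie above $2$. Let $c_F$ be the minimum of $1/9$ and of the numbers $(q-1)/(q^2+1)$ for these primes. Then (c) follows from (b) and Proposition \ref{prop:count}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
By Theorem \ref{thm:main}(b), such a curve has area less than $36\pi d$. By Borel's theorem \cite{Borel}, there are only finitely many conjugacy classes of arithmetic Fuchsian groups of bounded coarea.
\end{proof}

\subsection{Characteristic zero}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
Pulling back to a cover multiplies $d$ and $\kappa(X)$ by the same factor, so we may assume that $g(X)\geq2$. The scheme of $g^r_d$'s on $X$ is defined over $\overline\Q$ and is non-empty. So there is a $g^r_d$ defined over a number field. Represent it by functions $f_0,\dots,f_r$. Their Wronskian with respect to a non-constant function $t$ is non-zero.

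At all but finitely many places, the linear series reduces to a $g^r_d$ on the reduction of $X$, the function $t$ remains separating, and the Wronskian remains non-zero. Choose such a place above a good prime $\fp\mid p$, where $p>4r^2$ splits completely in $F$.

Pull the reduced series back along the separable morphism $X'_\fp\to X_\fp$ of Lemma \ref{lem:fine}. This does not change the ratio $d/\kappa$. The Wronskian is still non-zero, so $f_0,\dots,f_r$ are linearly independent over $k(X'_\fp)^p$. Proposition \ref{prop:wronskian} now gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:area}]
Let $\Gamma$ be such a group. There is a Shimura curve $X$ with a morphism to $\Gamma\backslash\HH$ whose degree $e$ is the ratio of the areas. By Theorem \ref{thm:complex},
$$\frac{e\cdot\area(\Gamma\backslash\HH)}{32\pi}=\frac{\kappa(X)}8<\gon X\leq e\cdot\gon(\Gamma\backslash\HH)\leq e\left\lfloor\frac{g+3}2\right\rfloor.$$
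Dividing by $e$ gives the claim.
\end{proof}

\section{Limits of our methods}\label{sec:limits}

We do not know whether the constant $c_F$ in Theorem \ref{thm:main}(c) can be chosen independently of $F$. Two kinds of primes stand in the way.

At a ramified prime we have no replacement for Proposition \ref{prop:structure}(iv). Its proof uses that $p$ is a uniformizer of $\OO_\fp$, and both of our non-vanishing arguments depend on it through \eqref{eq:pcurv}.

At an unramified prime above $2$, the results of Section \ref{sec:lb} remain valid, but $Q=q/2$. The argument of Lemma \ref{lem:gap} then does not exclude a convergent of small degree with $\mu=q/2$ and value $\Phi^*f$ at infinity. Such a convergent would make nearly all $c\leq q$ inadmissible.

The order of growth in our theorems is optimal, because $\gon X_\fp\leq(g(X)+3)/2$. We do not claim that the constants are optimal. Theorem \ref{thm:complex} proves a consequence of Selberg's conjecture, but it gives no new bound for $\lambda_1$ itself.

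\section{Summary of results}

Table \ref{tab:summary} lists our bounds. The third column refers to $d/\kappa(X)$, where $d$ is the gonality, except in the second row, where it is the degree of a $g^r_d$.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|l|c|l|}
\hline
Field & Hypothesis & Bound & Reference\\
\hline
$\C$ & none & $>1/8$ & Theorem \ref{thm:complex}\\
$\C$ & $g^r_d$ with $r\geq1$ & $>r/(4r+4)$ & Theorem \ref{thm:complex}\\
$\Fbar$ & $\fp$ good, $F_\fp=\Q_p$ & $>1/8$ & Theorem \ref{thm:main}(a)\\
$\Fbar$ & $\fp$ good, odd, unramified & $>(1-p^{-2})/8$ & Theorem \ref{thm:main}(b)\\
$\Fbar$ & $\fp$ good & $\geq(q-1)/(q^2+1)$ & Proposition \ref{prop:count}\\
\hline
\end{tabular}
\vspace{3mm}
\caption{Lower bounds for a Shimura curve $X$ and its reductions.}
\label{tab:summary}
\end{table}

\begin{thebibliography}{99}

\bibitem{abramovich}
{\sc D.~Abramovich}, {\em A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996), pp.~1005--1011.

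\bibitem{BBM}
{\sc P.~Berthelot, L.~Breen, and W.~Messing}, {\em Th\'eorie de Dieudonn\'e cristalline II}, Lecture Notes in Math. 930, Springer, 1982.

\bibitem{BO}
{\sc P.~Berthelot and A.~Ogus}, {\em Notes on crystalline cohomology}, Princeton University Press, 1978.

\bibitem{BlomerBrumley}
{\sc V.~Blomer and F.~Brumley}, {\em On the Ramanujan conjecture over number fields}, Ann. of Math. (2), 174 (2011), pp.~581--605.

\bibitem{Bombieri}
{\sc E.~Bombieri}, {\em Counting points on curves over finite fields (d'apr\`es S.~A.~Stepanov)}, S\'eminaire Bourbaki, Exp. 430, Lecture Notes in Math. 383, Springer, 1974, pp.~234--241.

\bibitem{Borel}
{\sc A.~Borel}, {\em Commensurability classes and volumes of hyperbolic $3$-manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4), 8 (1981), pp.~1--33.

\bibitem{BLY}
{\sc J.-P. Bourguignon, P.~Li, and S.-T. Yau}, {\em Upper bound for the first eigenvalue of algebraic submanifolds}, Comment. Math. Helv., 69 (1994), pp.~199--207.

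\bibitem{Buzzard}
{\sc K.~Buzzard}, {\em Integral models of certain Shimura curves}, Duke Math. J., 87 (1997), pp.~591--612.

\bibitem{Carayol}
{\sc H.~Carayol}, {\em Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math., 59 (1986), pp.~151--230.

\bibitem{DM}
{\sc P.~Deligne and D.~Mumford}, {\em The irreducibility of the space of curves of given genus}, Inst. Hautes \'Etudes Sci. Publ. Math., 36 (1969), pp.~75--109.

\bibitem{Hoshi}
{\sc Y.~Hoshi}, {\em Frobenius-projective structures on curves in positive characteristic}, Publ. Res. Inst. Math. Sci., 56 (2020), pp.~401--430.

\bibitem{Ihara74}
{\sc Y.~Ihara}, {\em Schwarzian equations}, J. Fac. Sci. Univ. Tokyo Sect. IA Math., 21 (1974), pp.~97--118.

\bibitem{Ihara81}
{\sc Y.~Ihara}, {\em Some remarks on the number of rational points of algebraic curves over finite fields}, J. Fac. Sci. Univ. Tokyo Sect. IA Math., 28 (1981), pp.~721--724.

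\bibitem{Katz70}
{\sc N.~M. Katz}, {\em Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Inst. Hautes \'Etudes Sci. Publ. Math., 39 (1970), pp.~175--232.

\bibitem{Katz72}
{\sc N.~M. Katz}, {\em Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math., 18 (1972), pp.~1--118.

\bibitem{KimSarnak}
{\sc H.~H. Kim}, {\em Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$}, with appendices by D.~Ramakrishnan and by H.~H. Kim and P.~Sarnak, J. Amer. Math. Soc., 16 (2003), pp.~139--183.

\bibitem{LiYau}
{\sc P.~Li and S.-T. Yau}, {\em A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math., 69 (1982), pp.~269--291.

\bibitem{LMR}
{\sc D.~D. Long, C.~Maclachlan, and A.~W. Reid}, {\em Arithmetic Fuchsian groups of genus zero}, Pure Appl. Math. Q., 2 (2006), pp.~569--599.

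\bibitem{MPSS}
{\sc P.~Mercuri, O.~Padurariu, F.~Saia, and C.~Stirpe}, {\em Point counts, automorphisms, and gonalities of Shimura curves}, preprint, arXiv:2507.15992.

\bibitem{Messing}
{\sc W.~Messing}, {\em The crystals associated to Barsotti--Tate groups: with applications to abelian schemes}, Lecture Notes in Math. 264, Springer, 1972.

\bibitem{Mochizuki}
{\sc S.~Mochizuki}, {\em A theory of ordinary $p$-adic curves}, Publ. Res. Inst. Math. Sci., 32 (1996), pp.~957--1152.

\bibitem{Morita}
{\sc Y.~Morita}, {\em Reduction modulo $\mathfrak P$ of Shimura curves}, Hokkaido Math. J., 10 (1981), pp.~209--238.

\bibitem{NguyenSaito}
{\sc K.~V. Nguyen and M.-H. Saito}, {\em $d$-gonality of modular curves and bounding torsions}, preprint, arXiv:alg-geom/9603024.

\bibitem{Ogg74}
{\sc A.~P. Ogg}, {\em Hyperelliptic modular curves}, Bull. Soc. Math. France, 102 (1974), pp.~449--462.

\bibitem{Poonen}
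{\sc B.~Poonen}, {\em Gonality of modular curves in characteristic $p$}, Math. Res. Lett., 14 (2007), pp.~691--701.

\bibitem{Schmidt}
{\sc W.~M. Schmidt}, {\em On continued fractions and Diophantine approximation in power series fields}, Acta Arith., 95 (2000), pp.~139--166.

\bibitem{Shidlovskii}
{\sc A.~B. Shidlovskii}, {\em Transcendental numbers}, de Gruyter Studies in Mathematics 12, de Gruyter, 1989.

\bibitem{SV}
{\sc K.-O. St\"ohr and J.~F. Voloch}, {\em Weierstrass points and curves over finite fields}, Proc. London Math. Soc. (3), 52 (1986), pp.~1--19.

\bibitem{Voight}
{\sc J.~Voight}, {\em Shimura curves of genus at most two}, Math. Comp., 78 (2009), pp.~1155--1172.

\bibitem{Zograf}
{\sc P.~Zograf}, {\em A spectral proof of Rademacher's conjecture for congruence subgroups of the modular group}, J. Reine Angew. Math., 414 (1991), pp.~113--116.

\end{thebibliography}

\end{document}
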